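# Positive density of traces for thin subgroups and subsemigroups of $\mathrm{SL}_2(\mathbb Z)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda$ be a subgroup or a subsemigroup of $\mathrm{SL}_2(\mathbb Z)$ with critical exponent $\delta>231/256$. We prove that the traces of $\Lambda$ form a set of positive lower density, and that the same holds in every arithmetic progression containing a trace. Neither finite generation nor the presence of a parabolic element is assumed. Under a hypothesis of stability under taking subsegments, we also obtain a weighted mean square bound of the optimal order for the multiplicities of the traces. The proof moves closed geodesics by Hecke correspondences and counts coincidences by means of a Doeblin–Fortet inequality which is uniform in the level. For example, a positive proportion of the integers are traces of periodic continued fractions with partial quotients at most 8.

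## 1. Introduction

Throughout, $\Lambda$ is a subgroup, or more generally a subsemigroup, of $\mathrm{SL}_2(\mathbb Z)$, and $\|\gamma\|$ is the Euclidean norm of the matrix $\gamma$. For any subset $\mathcal S$ of $\mathrm{SL}_2(\mathbb Z)$ we put
$$\mathcal S_T=\{\gamma\in\mathcal S:\|\gamma\|\le T\},\qquad \delta(\mathcal S)=\limsup_{T\to\infty}\frac{\log|\mathcal S_T|}{2\log T}.$$
We call $\delta(\mathcal S)$ the exponent of $\mathcal S$. For a subgroup it is the usual critical exponent.

We study the size of the set $\operatorname{tr}\Lambda$. When $\delta(\Lambda)>1/2$ there are many more matrices of norm at most $T$ than possible traces, so one expects $\operatorname{tr}\Lambda$ to be large. Local–global conjectures to this effect were made by Bourgain and Kontorovich [6] for continued fraction semigroups, in connection with a problem of McMullen [14], and by Kontorovich and Zhang [13] for groups.

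If $\Lambda$ contains a unipotent $u$, then $k\mapsto\operatorname{tr}(\gamma u^k)$ is an arithmetic progression. A density one theorem is proved in [13] for punctured covers of the modular surface with exponent close to 1. The authors of [13] point out that, without a puncture, known methods do not even give a positive proportion of the integers. The elementary estimate
$$\#\{\gamma\in \mathrm{SL}_2(\mathbb Z):\|\gamma\|\le T,\ \operatorname{tr}\gamma=t\}\ll_\varepsilon T^{1+\varepsilon},\tag{1.1}$$
which follows from $bc=a(t-a)-1$ and the divisor bound, only shows that $T^{2\delta}$ matrices have $\gg T^{2\delta-1-\varepsilon}$ distinct traces. Much more is known for matrix entries [4, 5, 18, 20].

We solve the positive proportion problem for every $\Lambda$ with $\delta(\Lambda)>231/256=0.9023\ldots$ The results are stated in Section 2. They are applied in Section 3 to continued fractions and to covers of the modular surface, and proved in Section 4.

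As an illustration, consider the products of an even number of matrices $\left(\begin{smallmatrix}a&1\\1&0\end{smallmatrix}\right)$ with $1\le a\le 8$. Their exponent is $\delta=0.904\ldots$ A positive proportion of the integers $t$ are traces of at least $c\,t^{2\delta-1}$ such products (Corollary 3.1). This is the multiplicity predicted by counting.

**Notation.** *We write $\Gamma=\mathrm{PSL}_2(\mathbb Z)$ and $G=\mathrm{PSL}_2(\mathbb R)$. Real matrices of positive determinant are viewed as elements of $G$. They act by isometries on the hyperbolic plane $\mathbb H$, which has distance $d$ and area element $dz$. We put $|g|=d(i,gi)$, so that $\|g\|^2=2\cosh|g|$ for $g\in\mathrm{SL}_2(\mathbb R)$.*

*We set $X=\Gamma\backslash\mathbb H$ and $X_q=\Gamma_0(q)\backslash\mathbb H$, where $\Gamma_0(q)\subset\Gamma$ is the usual congruence subgroup. Implied constants may depend on the set of matrices under study, but never on $T$, $R$ or $q$.*

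## 2. Hypotheses and statement of the results

For an integer $t\ge3$, let
$$\beta(t)=\frac1{2\sqrt{t^2-4}}\sum_{[\gamma]}\ell_0(\gamma)=\sum_{\Delta u^2=t^2-4}\frac{L(1,\chi_\Delta)}u .$$
The first sum is over the conjugacy classes of $\Gamma$ with $|\operatorname{tr}\gamma|=t$, and $\ell_0(\gamma)$ is the length of the underlying primitive closed geodesic. The second sum is over discriminants $\Delta$ and integers $u\geq1$, and the equality is Dirichlet's class number formula. We have
$$0<\beta(t)\ll\log^2t,\qquad \sum_{3\le t\le T}\beta(t)^2\ll T.\tag{2.1}$$
The first bound follows from $L(1,\chi_\Delta)\ll\log\Delta$. The second is contained in the theorem of Peter [16], who proved the asymptotic formula predicted in [3].

Given $\mathcal S\subset\mathrm{SL}_2(\mathbb Z)$, let $m_T(t)=\#\{\gamma\in\mathcal S_T:|\operatorname{tr}\gamma|=t\}$.

**Hypothesis $(\mathcal H)$.** *There are constants $D\ge0$ and $\delta\in(231/256,1]$ with the following properties.*

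(H1) *If $\gamma\in\mathcal S$ and $x,x'$ lie in this order on the geodesic segment $[i,\gamma i]$, then there are $g\in\Gamma$ and $\gamma'\in\mathcal S$ such that $d(gx,i)\le D$ and $d(gx',\gamma'i)\le D$.*

(H2) *We have $|\mathcal S_T|\ll T^{2\delta}$.*

**Theorem 2.1.** *Under Hypothesis $(\mathcal H)$, the following hold for $T\ge2$.*

(a) $\displaystyle\sum_{t\ge3}\frac{m_T(t)^2}{\beta(t)}\ll T^{4\delta-1}$.

(b) *Every set $\mathcal B\subset\mathcal S_T$ of hyperbolic matrices has $\gg T\,(|\mathcal B|/T^{2\delta})^4$ distinct traces.*

(c) *If moreover $|\mathcal S_T|\gg T^{2\delta}$ for large $T$, then there is $c>0$ such that, for large $T$, at least $cT$ integers $t\le 2T$ satisfy $m_T(t)\ge cT^{2\delta-1}$.*

The next statement requires no regularity hypothesis.

**Theorem 2.2.** *Let $\Lambda$ be any subgroup or subsemigroup of $\mathrm{SL}_2(\mathbb Z)$ with $\delta(\Lambda)>231/256$. Then, for every $t_0\in\operatorname{tr}\Lambda$ and every $n\ge1$,*
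$$\liminf_{T\to\infty}\frac1T\,\#\{t\in\operatorname{tr}\Lambda:\ |t|\le T,\ t\equiv t_0 \bmod n\}>0.$$

***Remarks.***

1. *Under the assumption of* (c), *the bound* (a) *has the exact order of magnitude, by* (1.1), (2.1) *and the Cauchy–Schwarz inequality. It also gives $\sum_{t\ge3}m_T(t)^2\ll T^{4\delta-1}\log^2T$, whereas* (1.1) *gives $T^{2\delta+1+\varepsilon}$.*

2. *The threshold is $1-\sigma/4$, where $\sigma=\frac12-\frac7{64}$ comes from the bounds of Kim and Sarnak [12]. Only spectral gaps for congruence subgroups of $\Gamma$ are used. No expansion property of $\Lambda$ itself is needed.*

3. *The traces have density zero when $\delta(\Lambda)<1/2$. We do not treat the range $1/2\le\delta\le231/256$, and we do not prove that almost every admissible integer is a trace.*

The proof rests on the fact that a Hecke correspondence preserves the trace of a closed geodesic. We show that the Hecke neighbours of the geodesics coming from $\mathcal S$ overlap little, so that they fill a positive proportion of all closed geodesics. Moving within a fixed discriminant by split primes, with the help of a spectral gap, goes back to Linnik's ergodic method; see [8], and [1] for large subcollections of closed geodesics.

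The overlaps are counted by the trace of a positive kernel on $X_q$, which we bound by a Doeblin–Fortet inequality. Deriving such an inequality, with the $L^1$ norm as weak norm, from pointwise domination by a kernel with a spectral gap is a device from Markov chain theory; see Hervé [10, Appendice]. Here the weak norm is estimated separately, using Hecke operators.

## 3. Examples

### 3.1. Application to continued fractions

Let $\mathcal A$ be a finite set of positive integers. Let $\Gamma_{\mathcal A}$ be the semigroup of products of an even number of matrices $\left(\begin{smallmatrix}a&1\\1&0\end{smallmatrix}\right)$ with $a\in\mathcal A$, and let $\mathcal M_{\mathcal A}(t)$ be the number of its elements of trace $t$. The exponent of $\Gamma_{\mathcal A}$ is the Hausdorff dimension $\delta_{\mathcal A}$ of the set of continued fractions with partial quotients in $\mathcal A$ [9].

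**Corollary 3.1.** *If $\delta_{\mathcal A}>231/256$, then*
$$\sum_{3\le t\le T}\frac{\mathcal M_{\mathcal A}(t)^2}{\beta(t)}\ll T^{4\delta_{\mathcal A}-1},$$
*and for some $c>0$ the set $\{t:\mathcal M_{\mathcal A}(t)\ge c\,t^{2\delta_{\mathcal A}-1}\}$ has positive lower density.*

By the numerical values in [11], the hypothesis holds for $\mathcal A=\{1,\dots,A\}$ with $A\ge8$.

The lower bound $t^{2\delta_{\mathcal A}-1-o(1)}$ is conjectured for all large admissible $t$ in [6, Conjecture 1.11]. The same paper proves, for $\delta_{\mathcal A}$ close enough to 1, an exponent of distribution close to $1/3$ and the existence of infinitely many traces with at most four prime factors.

**Proof of Corollary 3.1.** The entries of an element of $\Gamma_{\mathcal A}$ are nonnegative and the upper left one is the largest. Hence $\|\gamma\gamma'\|\ge\frac14\|\gamma\|\|\gamma'\|$ and $\|\gamma\|\le2\operatorname{tr}\gamma$ on $\Gamma_{\mathcal A}$. By the first inequality and Lemma A.1 of the Appendix, all of Theorem 2.1 applies. By the second, $\mathcal M_{\mathcal A}(t)=m_{2T}(t)$ for $t\le T$. Finally $\mathcal M_{\mathcal A}(t)\ge m_T(t)$ for all $t$. $\square$

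### 3.2. Application to covers of the modular surface

Let $\Lambda$ be a subgroup. The lengths $\ell$ of the closed geodesics of $\Lambda\backslash\mathbb H$ are given by $2\cosh(\ell/2)=|\operatorname{tr}\gamma|$, with $\gamma\in\Lambda$ hyperbolic.

**Corollary 3.2.** *If $\delta(\Lambda)>231/256$, then for large $L$ the number of distinct lengths at most $L$ of closed geodesics on $\Lambda\backslash\mathbb H$ is $\asymp e^{L/2}$. If $\Lambda$ is also convex cocompact, all of Theorem 2.1 holds with $\mathcal S=\Lambda$ and $\delta=\delta(\Lambda)$.*

A normal subgroup with amenable quotient of a non-elementary Fuchsian group has the same exponent as the whole group [17]. Theorem 2.2 therefore has the following consequence.

**Corollary 3.2′.** *The traces of the commutator subgroup of any finite index subgroup of $\mathrm{SL}_2(\mathbb Z)$ have positive lower density in every residue class that they meet.*

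For the commutator subgroup of $\Gamma(2)$, this is a positive proportion form of a conjecture of Ogrodnik [15, Conjecture 1.6].

**Proof of Corollary 3.2.** The upper bound holds because traces are integers, and the lower bound is Theorem 2.2. If $\Lambda$ is convex cocompact, then $|\Lambda_T|\asymp T^{2\delta}$ [19], and every point of $[i,\gamma i]$, for $\gamma\in\Lambda$, lies within a bounded distance of $\Lambda i$. If $x,x'$ are close to $\gamma_1i,\gamma_2i$ with $\gamma_1,\gamma_2\in\Lambda$, then (H1) holds with $g=\gamma_1^{-1}$ and $\gamma'=\gamma_1^{-1}\gamma_2$. $\square$

## 4. Proof of Theorems 2.1 and 2.2

In Sections 4.1–4.3 we assume $(\mathcal H)$ and put
$$\sigma=\frac{25}{64},\qquad \kappa=1-\delta,\qquad\text{so that}\qquad 0\le\kappa<\frac\sigma4<\sigma^2 .$$
Besides (2.1), we use two known facts.

**(S1)** For every $q$, the spectrum of the Laplacian on the functions of mean zero in $L^2(X_q)$ lies in $[\frac14-(\frac7{64})^2,\infty)$ [12]. The corresponding spherical functions are uniformly $O(e^{-\sigma s})$ at distance $s$. Hence the operator $A_r$ of averaging over balls of radius $r$ has norm $O(e^{-\sigma r})$ on these functions, with an absolute constant.

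**(S2)** For squarefree $q$, let $\mathcal D_q$ be the set of integer matrices of determinant $q$, taken up to sign. For $F\in L^2(\Gamma\backslash G)$, let $\Theta_qF(g)$ be the average of $F(\alpha g)$ over $\alpha\in\Gamma\backslash\mathcal D_q$. For a prime $p$, the norm of $\Theta_p$ on functions of mean zero is at most $2p^{-\sigma}$. This follows from [12] and Deligne's bound for holomorphic forms; see [7] for the formulation in terms of operators. Also $\Theta_{pp'}=\Theta_p\Theta_{p'}$ for distinct primes $p,p'$.

### 4.1. Segments which follow $\mathcal S$

For $z,w\in\mathbb H$, put $h(z,w)=1$ if there are $g\in\Gamma$, $\gamma\in\mathcal S$ and points $x,x'$, in this order on $[i,\gamma i]$, such that
$$d(gz,x)\le1,\qquad d(gw,x')\le1.$$
Put $h(z,w)=0$ otherwise. The function $h$ is Borel and invariant under the diagonal action of $\Gamma$. By (H1), if $h(z,w)=1$, then there are $g\in\Gamma$ and $\gamma'\in\mathcal S$ with
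$$d(gz,i)\le D+1,\qquad d(gw,\gamma'i)\le D+1,\qquad |\gamma'|\le d(z,w)+2D+2.\tag{4.1}$$

**Lemma 4.1.** *Suppose that $h(z,w)=1$, and let $v\in[z,w]$ be at distance at least 2 from both $z$ and $w$. Then $h(z,u)=h(u,w)=1$ whenever $d(u,v)\le1/2$.*

**Proof.** We may take $g=1$ in the definition of $h$. Let $L=d(z,w)$ and $s=d(z,v)$. In the hyperboloid model we have $v=az+bw$, where
$$a=\frac{\sinh(L-s)}{\sinh L}\le e^{-2},\qquad b=\frac{\sinh s}{\sinh L}\le e^{-2}.$$
Consider a closed half-plane containing $[x,x']$. The hyperbolic sine of the signed distance to its boundary, counted positively outside, is a linear form in this model. It is at most $\sinh1$ at $z$ and $w$, hence at most $2e^{-2}\sinh1<\sinh\frac12$ at $v$.

The distance from $v$ to the convex set $[x,x']$ is the supremum of its distances to such half-planes. So $d(v,x'')\le1/2$ for some $x''\in[x,x']$. Then $d(u,x'')\le1$, and the pairs $(x,x'')$ and $(x'',x')$ give the result. $\square$

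**Lemma 4.2.** *For $s\ge2$, let $F_s(g)=h(gi,g(e^si))$. The integral of $F_s$ for the invariant probability measure of $\Gamma\backslash G$ is $O(e^{-\kappa s})$.*

**Proof.** Identify $G$ with the unit tangent bundle of $\mathbb H$. By (4.1), a point where $F_s=1$ has a lift based within $D+1$ of $i$, whose geodesic is at time $s$ within $D+1$ of some point $\gamma'i$. By (H2), there are $O(e^{\delta s})$ possibilities for $\gamma'$.

Two points of a circle of radius $s$ which subtend an angle $\varphi$ at the centre are at a distance $\rho$ with $\sinh(\rho/2)=\sinh s\,\sin(\varphi/2)$. So, for a given base point and a given $\gamma'$, the possible directions have measure $O(e^{-s})$. Summing over $\gamma'$ proves the lemma. $\square$

### 4.2. A bound for loops on $X_q$

Let $q$ be a product of two distinct primes. Let $V\asymp q$ be the area of $X_q$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to the probability measure $d\nu=dz/V$ on $X_q$. For $R\ge3$, put
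$$k_R(z,w)=h(z,w)\,h(qz,qw)\,\mathbf 1\{|d(z,w)-R|\le1\}.$$
The isometry $\alpha_q:z\mapsto qz$ conjugates $\Gamma_0(q)$ into $\Gamma$, so $k_R$ is invariant under the diagonal action of $\Gamma_0(q)$. We obtain a kernel on $X_q\times X_q$ and an operator:
$$K_R(z,w)=e^{-R}\sum_{\gamma\in\Gamma_0(q)}k_R(z,\gamma w),$$
$$K_Rf(z)=\int_{X_q}K_R(z,w)f(w)\,dw=e^{-R}\int_{\mathbb H}k_R(z,w)f(w)\,dw .$$
By (4.1), $K_R(z,w)$ vanishes unless $z$ is within $D+1$ of $\Gamma i$. It is at most the number of $\gamma\in\Gamma$ with $d(z,\gamma z)\le2R+2$. Hence the kernel $K_R$ is bounded in terms of $R$ and $D$ only.

**Proposition 4.1.** *Let $R$ be large enough, let $T=e^{R/2}$, and suppose that $T^\sigma\le q\le4T^\sigma$. Then*
$$\int_{X_q}K_R(z,z)\,dz\ll T^{-4\kappa}.$$

The proof uses the following three properties.

**Lemma 4.3.** *For $r,s\ge3$ we have:*

(i) *$K_{r+s}(z,w)\le2\int_{X_q}K_r(z,u)K_s(u,w)\,du$ for all $z,w$;*

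(ii) *$\|K_rf\|_2\le C_0e^{-\sigma r}\|f\|_2+C_0\|f\|_1$ for $f\ge0$, with an absolute constant $C_0$, and the same inequality for the adjoint $K_r^*$;*

(iii) *$\|K_r\mathbf 1\|_1=\|K_r^*\mathbf 1\|_1\ll e^{-2\kappa r}+q^{-\sigma}e^{-\kappa r}$.*

**Proof.** (i) Suppose that $k_{r+s}(z,w)=1$, and write $d(z,w)=r+s+2\epsilon$ with $|\epsilon|\le1/2$. Let $v\in[z,w]$ satisfy $d(z,v)=r+\epsilon$. Apply Lemma 4.1 to $(z,w)$ and to $(qz,qw)$. It shows that $k_r(z,u)k_s(u,w)=1$ on the ball of centre $v$ and radius $1/2$, whose area exceeds $1/2$. Thus
$$k_{r+s}(z,w)\le2\int_{\mathbb H}k_r(z,u)k_s(u,w)\,du.$$
Replace $w$ by $\gamma w$ and sum over $\gamma\in\Gamma_0(q)$.

(ii) A ball of radius $r+1$ has area less than $9e^r$. So both $K_rf$ and $K_r^*f$ are at most $9A_{r+1}f$ pointwise. By (S1), $\|A_{r+1}f\|_2\le\|f\|_1+O(e^{-\sigma r})\|f\|_2$.

(iii) The two norms are equal by Fubini's theorem. In polar coordinates, with $dg$ the invariant probability measure,
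$$\|K_r\mathbf 1\|_1=2\pi e^{-r}\int_{r-1}^{r+1}\sinh s\int_{\Gamma_0(q)\backslash G}F_s(g)F_s(\alpha_qg)\,dg\,ds .$$
We have $\mathcal D_q=\Gamma\alpha_q\Gamma$ and $\Gamma\cap\alpha_q^{-1}\Gamma\alpha_q=\Gamma_0(q)$. The inner integral is therefore the scalar product $\langle F_s,\Theta_qF_s\rangle$ in $L^2(\Gamma\backslash G)$. Since $F_s$ is an indicator function, (S2) bounds it by
$$\Big(\int F_s\Big)^2+4q^{-\sigma}\int F_s.$$
Lemma 4.2 completes the proof. $\square$

**Proof of Proposition 4.1.** Let $\sigma'=\sigma/2+2\kappa$, so that $\sigma'<\sigma$. Fix $r_0\ge3$ such that $2C_0e^{-\sigma r}\le e^{-\sigma'r}$ for all $r\ge r_0$. For $R\ge2r_0$ we can write $R/2=Jr$ with $J$ a positive integer and $r_0\le r\le2r_0$. Put
$$\theta=e^{-\sigma'r},\qquad \lambda=e^{-2\kappa r}.$$
These numbers are bounded away from 0, and $\theta/\lambda\le e^{-\sigma r_0/2}<1$. Consequently, for nonnegative numbers $x_j$ and a fixed constant $C$,
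$$x_{j+1}\le\theta x_j+C\lambda^j\ \ (1\le j<J)\quad\Longrightarrow\quad x_j\ll\theta^jx_1+\lambda^j\ \ (1\le j\le J).\tag{4.2}$$
We apply this twice.

First let $u_j=K_{jr}^*\mathbf 1$, that is, $u_j(w)=\int_{X_q}K_{jr}(z,w)\,dz$. For $j\le J$ we have
$$q^{-\sigma}\le T^{-\sigma^2}\le T^{-\kappa}\le e^{-\kappa jr}.$$
So (iii) gives $\|u_j\|_1\ll\lambda^j$. By (i), $u_{j+1}\le2K_r^*u_j$, and then (ii) gives
$$\|u_{j+1}\|_2\le\theta\|u_j\|_2+2C_0\|u_j\|_1 .$$
Since $u_1\le9$, we deduce from (4.2) that
$$\|u_j\|_2\ll\lambda^j\qquad(1\le j\le J).\tag{4.3}$$

Next let $f_{j,w}(z)=V K_{jr}(z,w)$. Then $\|f_{j,w}\|_1=u_j(w)$. The Hilbert–Schmidt norm $H_j$ of $K_{jr}$ is given by
$$H_j^2=\iint_{X_q\times X_q}K_{jr}(z,w)^2\,dz\,dw=\int\|f_{j,w}\|_2^2\,d\nu(w).$$
By (i), $f_{j+1,w}\le2K_rf_{j,w}$. So (ii) gives
$$\|f_{j+1,w}\|_2\le\theta\|f_{j,w}\|_2+2C_0u_j(w).$$
Taking the $L^2(\nu)$ norm in $w$, we obtain $H_{j+1}\le\theta H_j+2C_0\|u_j\|_2$. The kernel $K_r$ is bounded and $K_r\mathbf 1\le9$, so $H_1^2\ll V\ll q$. Now (4.2) and (4.3) give
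$$H_J\ll q^{1/2}\theta^J+\lambda^J\ll T^{\sigma/2-\sigma'}+T^{-2\kappa}\ll T^{-2\kappa}.$$

Finally, by (i) and the Cauchy–Schwarz inequality,
$$\int_{X_q}K_R(z,z)\,dz\le2\iint K_{R/2}(z,u)K_{R/2}(u,z)\,du\,dz\le2H_J^2\ll T^{-4\kappa}.\qquad\square$$

### 4.3. Proof of Theorem 2.1

Let $R$ be large and $T=e^{R/2}$. Let $\mathcal P$ be the set of primes in $(T^{\sigma/2},2T^{\sigma/2}]$, and let $P=|\mathcal P|$. Since $\sigma/2>2\kappa$, we have
$$P\ge T^{2\kappa}\log T.\tag{4.4}$$

*Loops on $X$.* The group $\Gamma$ acts on $\mathbb H\times\Gamma$ by $g(z,\gamma)=(gz,g\gamma g^{-1})$. For an invariant function $\Phi\ge0$ and an integer $t\ge3$, write
$$I_t(\Phi)=\int_X\ \sum_{\gamma\in\Gamma,\ |\operatorname{tr}\gamma|=t}\Phi(z,\gamma)\,dz,\qquad I(\Phi)=\sum_{t\ge3}I_t(\Phi).$$
Put
$$b(z,\gamma)=\mathbf 1\{|d(z,\gamma z)-R|\le1\},\qquad \omega(z,\gamma)=h(z,\gamma z)\,b(z,\gamma),\qquad \mu(t)=I_t(\omega).$$
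We shall prove that
$$\sum_{t\ge3}\frac{\mu(t)^2}{\beta(t)}\ll T^{3-4\kappa}=T^{4\delta-1}.\tag{4.5}$$

Suppose that $\gamma$ has translation length $\ell$ and that $z$ is at distance $\rho$ from its axis. Then
$$\sinh\tfrac12d(z,\gamma z)=\cosh\rho\,\sinh\tfrac\ell2,\qquad 2\sinh\tfrac\ell2=\sqrt{t^2-4}.$$
The $\rho$-neighbourhood of the axis has area $2\ell_0(\gamma)\sinh\rho$ modulo the centralizer of $\gamma$. Unfolding each conjugacy class, we find
$$\mu(t)\le I_t(b)\ll T\beta(t),\qquad\text{and}\qquad I_t(b)=0\ \text{ for }t>4T.\tag{4.6}$$

By (4.1), every orbit on which $\omega=1$ contains a pair $(z,\gamma)$ with $d(z,i)\le D+1$ and $d(\gamma i,\gamma'i)\le2D+2$, for some $\gamma'\in\mathcal S$ of norm $O(T)$. So (H2) gives
$$I(\omega)\ll T^{2-2\kappa}.\tag{4.7}$$

*Hecke neighbours.* For $p\in\mathcal P$, define the invariant function
$$N_p(z,\gamma)=\sum_{\substack{\alpha\in\Gamma\backslash\mathcal D_p\\ \alpha\gamma\alpha^{-1}\in\Gamma}}\omega(\alpha z,\alpha\gamma\alpha^{-1}).$$
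It vanishes where $b=0$, because $\alpha$ is an isometry.

The cosets $\Gamma\alpha$ correspond to the sublattices $\mathbb Z^2\alpha$ of index $p$, hence to the lines of $\mathbb F_p^2$. The condition $\alpha\gamma\alpha^{-1}\in\Gamma$ says that $\gamma$ fixes the corresponding line. Let $\epsilon_p(t)=1$ if $t^2-4$ is a nonzero square modulo $p$, and $\epsilon_p(t)=0$ otherwise. When $\epsilon_p(\operatorname{tr}\gamma)=1$, exactly two lines are fixed, and in particular $N_p(z,\gamma)\le2$.

We claim that
$$I_t(N_p)=2\mu(t)\qquad\text{if }\epsilon_p(t)=1.\tag{4.8}$$
Let $W=\left(\begin{smallmatrix}0&-1\\p&0\end{smallmatrix}\right)$. The group $\Gamma$ acts transitively on the right on $\Gamma\backslash\mathcal D_p$, and the stabilizer of $\Gamma W$ is $\Gamma_0(p)$. Unfolding gives
$$I_t(N_p)=\int_{X_p}\sum_{\substack{\gamma\in\Gamma_0(p)\\|\operatorname{tr}\gamma|=t}}\omega(Wz,W\gamma W^{-1})\,dz=\int_{X_p}\sum_{\substack{\gamma\in\Gamma_0(p)\\|\operatorname{tr}\gamma|=t}}\omega(z,\gamma)\,dz .$$
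The second equality holds because $W$ normalizes $\Gamma_0(p)$. When the last integral is folded back to $X$, each $\gamma$ is counted once for each of its fixed lines. This proves (4.8).

Next let $p\ne p'$ belong to $\mathcal P$, and put $q=pp'$. By the Chinese remainder theorem, $\Gamma$ acts transitively on $(\Gamma\backslash\mathcal D_p)\times(\Gamma\backslash\mathcal D_{p'})$. Take as base point the cosets of $\alpha:z\mapsto z/p$ and $\alpha':z\mapsto p'z$. Its stabilizer $\Gamma^*$ consists of the matrices whose upper right entry is divisible by $p$ and whose lower left entry is divisible by $p'$. We have
$$\alpha\Gamma^*\alpha^{-1}=\Gamma_0(q),\qquad \alpha'z=q\,\alpha z.$$
Unfold to $\Gamma^*\backslash\mathbb H$, take $\alpha z$ as the new variable, and drop the restriction on the trace. Proposition 4.1 then gives
$$I(N_pN_{p'})\le\int_{X_q}\sum_{\gamma\in\Gamma_0(q)}k_R(z,\gamma z)\,dz=e^R\int_{X_q}K_R(z,z)\,dz\ll T^{2-4\kappa}.\tag{4.9}$$

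*Traces with many split primes.* Put
$$N(z,\gamma)=\sum_{p\in\mathcal P}\epsilon_p(\operatorname{tr}\gamma)N_p(z,\gamma),\qquad s(t)=\sum_{p\in\mathcal P}\epsilon_p(t).$$
By (4.8), $I_t(N)=2s(t)\mu(t)$. Since $\epsilon_pN_p^2\le2\epsilon_pN_p$, the estimates (4.4), (4.7) and (4.9) give
$$I(N^2)\le4P\,I(\omega)+\sum_{p\ne p'}I(N_pN_{p'})\ll P^2T^{2-4\kappa}.$$
Call $t$ *good* if $s(t)\ge P/4$. For such $t$, the Cauchy–Schwarz inequality and (4.6) yield
$$\tfrac14P^2\mu(t)^2\le I_t(N)^2\le I_t(b)\,I_t(N^2)\ll T\beta(t)\,I_t(N^2).$$
So the good traces contribute $\ll TP^{-2}I(N^2)\ll T^{3-4\kappa}$ to (4.5).

*The remaining traces.* We have $\epsilon_p(t)=1$ exactly when $t\equiv x+x^{-1}$ for some $x\in\mathbb F_p\setminus\{0,\pm1\}$. So $\epsilon_p$ has mean $(p-3)/(2p)\ge1/3$, and $s$ has mean $\bar s\ge P/3$. The functions $\epsilon_p$ are independent modulo $\prod_{p\in\mathcal P}p$. Hence the mean of $(s-\bar s)^4$ is $O(P^2)$.

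Let $\phi(x)=(\sin\pi x/\pi x)^2$, whose Fourier transform is $\max(0,1-|\xi|)$. If $f$ is periodic with period at most $8T$, Poisson summation shows that $\sum_{t\in\mathbb Z}\phi(t/8T)f(t)$ equals $8T$ times the mean of $f$. Expanding $(s-\bar s)^4$ expresses it as a sum of functions with periods at most $16T^{2\sigma}\le8T$. Therefore
$$\sum_{3\le t\le4T}(s(t)-\bar s)^4\ll\sum_{t\in\mathbb Z}\phi(t/8T)(s(t)-\bar s)^4\ll TP^2 .$$
If $t$ is not good, then $|s(t)-\bar s|\ge P/12$. So there are $O(T/P^2)$ such integers $t\le4T$. By (4.6) and (2.1), each contributes $O(T^2\log^2T)$ to (4.5). By (4.4), their total contribution is $O(T^{3-4\kappa})$. This proves (4.5).

*Conclusion.* Let $m^{(R)}(t)$ be the number of $\gamma\in\mathcal S$ with $|\operatorname{tr}\gamma|=t$ and $\big||\gamma|-R\big|\le1/2$. For such $\gamma$ we have $\omega(z,\gamma)=1$ whenever $d(z,i)\le1/4$. This ball meets the standard fundamental domain of $\Gamma$ in a set of positive area, so $m^{(R)}(t)\ll\mu(t)$. By (4.5),
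$$\Big(\sum_{t\ge3}m^{(R)}(t)^2/\beta(t)\Big)^{1/2}\ll e^{(4\delta-1)R/4}.$$
This also holds for bounded $R$, where only finitely many matrices occur.

Now let $T\ge2$ be arbitrary. We have $m_T\le\sum_Rm^{(R)}$, where $R$ runs over the integers in $[0,2\log T+1]$. The triangle inequality gives (a).

For (b), let $E\subset[3,2T]$ be the set of absolute values of the traces of $\mathcal B$. Two applications of the Cauchy–Schwarz inequality, with (a) and (2.1), give
$$|\mathcal B|\le\sum_{t\in E}m_T(t)\le\Big(\sum_{t\ge3}\frac{m_T(t)^2}{\beta(t)}\Big)^{1/2}\Big(|E|\sum_{3\le t\le2T}\beta(t)^2\Big)^{1/4}\ll T^{2\delta}\Big(\frac{|E|}T\Big)^{1/4}.$$

For (c), remove from $\mathcal S_T$ the non-hyperbolic elements, of which there are $O(T^{1+\varepsilon})$ by (1.1). Remove also the hyperbolic elements $\gamma$ with $m_T(|\operatorname{tr}\gamma|)<cT^{2\delta-1}$, of which there are at most $2cT^{2\delta}$. If $c$ is small, $\gg T^{2\delta}$ elements remain. The last display applied to them gives $|E|\gg T$, and (c) follows after decreasing $c$. $\square$

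### 4.4. Proof of Theorem 2.2

Let $\Lambda(n)$ be the semigroup of elements of $\Lambda$ congruent to the identity modulo $n$. Some residue class of $\Lambda$ modulo $n$ has exponent $\delta(\Lambda)$. Multiplication by a suitable positive power of one of its elements sends this class into $\Lambda(n)$. Hence $\delta(\Lambda(n))=\delta(\Lambda)$.

By Lemmas A.1 and A.2, $\Lambda(n)$ contains a semigroup $\mathcal S$ which satisfies $(\mathcal H)$ for some $\delta>231/256$, with $|\mathcal S_T|\asymp T^{2\delta}$.

Choose $\gamma_0\in\Lambda$ of trace $t_0$. For $\gamma\in\mathcal S$, the segments $[i,\gamma_0\gamma i]$ and $\gamma_0[i,\gamma i]$ have the same endpoint, and their origins are at distance $|\gamma_0|$. By convexity of the distance, points at proportional positions on them are at distance at most $|\gamma_0|$. So $\mathcal S\cup\gamma_0\mathcal S$ also satisfies $(\mathcal H)$.

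Apply Theorem 2.1(b) to this set, with $\mathcal B$ the set of hyperbolic elements of $(\gamma_0\mathcal S)_T$. By (1.1), $|\mathcal B|\gg T^{2\delta}$ for large $T$. We obtain $\gg T$ distinct traces of elements of $\Lambda$. They are all congruent to $t_0$ modulo $n$ and at most $2T$ in absolute value. $\square$

## Appendix. Verification of $(\mathcal H)$ for semigroups

Call a subsemigroup $\mathcal S$ of $\mathrm{SL}_2(\mathbb Z)$ *straight* if $\|gg'\|\gg\|g\|\|g'\|$ on $\mathcal S$. Equivalently, there is a constant $C$ such that $|gg'|\ge|g|+|g'|-C$ on $\mathcal S^1=\mathcal S\cup\{I\}$. The arguments below are of a standard kind; compare Bishop and Jones [2].

In $\mathbb H$, the distance from $y$ to $[z,w]$ is at most $\frac12(d(z,y)+d(y,w)-d(z,w))+O(1)$. So, if $\mathcal S$ is straight, there is $C_1$ such that $gi$ is within $C_1$ of $[i,gg'i]$ for all $g,g'\in\mathcal S^1$. It follows that
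$$d(gi,y)\le2C_1+\big||g|-d(i,y)\big|\qquad\text{for all }y\in[i,gg'i].\tag{A.1}$$

Let $E_R=\{g\in\mathcal S:R\le|g|<R+1\}$. Choose a maximal subset $E_R'$ such that $d(g_1i,g_2i)>4C_1+1$ for distinct $g_1,g_2\in E_R'$. By discreteness, $|E_R'|\ge c_1|E_R|$, with $c_1>0$ independent of $R$.

If $g_1g_1'=g_2g_2'$ with $g_1,g_2\in E_R'$ and $g_1',g_2'\in\mathcal S^1$, then (A.1) gives $d(g_1i,g_2i)\le4C_1+1$, so $g_1=g_2$. Hence the $|E_R'|^k$ products of $k$ elements of $E_R'$ are distinct. They move $i$ by at most $k(R+1)$. So, when $E_R$ is nonempty, the semigroup $\langle E_R'\rangle$ satisfies
$$\delta(\langle E_R'\rangle)\ge\frac{\log(c_1|E_R|)}{R+1}.\tag{A.2}$$

**Lemma A.1.** *Let $\mathcal S$ be a finitely generated straight semigroup with exponent $\delta>0$. Then* (H1) *holds, and $|\mathcal S_T|\asymp T^{2\delta}$ for large $T$.*

**Proof.** Write $\gamma\in\mathcal S$ as a word in the generators, with prefixes $\gamma_0=I,\gamma_1,\gamma_2,\dots$ For $0\le s\le|\gamma|$, let $k(s)$ be the least $k$ with $|\gamma_k|\ge s$. Then $k(s)$ is nondecreasing and $|\gamma_{k(s)}|=s+O(1)$. By (A.1), $\gamma_{k(s)}i$ is within a bounded distance of the point of $[i,\gamma i]$ at distance $s$ from $i$.

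For the points at distances $s\le s'$, we thus obtain (H1) with $g=\gamma_{k(s)}^{-1}$ and $\gamma'=\gamma_{k(s)}^{-1}\gamma_{k(s')}$. If this $\gamma'$ is the identity, we replace it by a fixed element of $\mathcal S$ and enlarge $D$.

By (A.2), $|E_R|\ll e^{\delta R}$. Summing over integers $R$ gives the upper bound for $|\mathcal S_T|$.

For the lower bound, let $n(R)=\#\{g\in\mathcal S^1:|g|\le R\}$. Cutting words at the index $k(R)$ shows that
$$n(R+R')\le n(R+C_2)\,n(R'+C_2)$$
for some constant $C_2$. So $\tilde n(R)=n(R+2C_2)$ is nondecreasing and submultiplicative. This implies $\delta\le R^{-1}\log\tilde n(R)$ for every $R>0$, that is, $\tilde n(R)\ge e^{\delta R}$. $\square$

**Lemma A.2.** *Let $\Lambda$ be a subsemigroup of $\mathrm{SL}_2(\mathbb Z)$, and let $1/2\le\delta'<\delta(\Lambda)$. Then $\Lambda$ contains a finitely generated straight semigroup of exponent greater than $\delta'$.*

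**Proof.** The exponent of a finite union is the largest of the exponents of its parts. By compactness, there is therefore a real matrix $\xi$ of norm 1 such that
$$\Lambda_U=\{g\in\Lambda:g/\|g\|\in U\}$$
has exponent $\delta(\Lambda)$ for every neighbourhood $U$ of $\xi$. These sets are infinite and $\det(g/\|g\|)=\|g\|^{-2}$. Hence $\xi=uv^{\mathsf T}$ has rank one.

If $v^{\mathsf T}u\ne0$, let $f=I$. Otherwise choose $f\in\Lambda$ which does not preserve the line $\mathbb Ru$. This is possible because the stabilizer of a line in $\mathrm{SL}_2(\mathbb Z)$ is cyclic up to sign, and so has exponent at most $1/2$. In both cases $f\xi$ has rank one and nonzero trace $v^{\mathsf T}fu$. In a suitable basis of $\mathbb R^2$, all four entries of $f\xi$ are then equal and nonzero.

Let $\mathcal C$ be the set of matrices which, in this basis and up to sign, have positive entries, with ratio at most 2 between any two entries of the same row or the same column. The set $\mathcal C$ is closed under multiplication, and $\|gg'\|\gg\|g\|\|g'\|$ on it. For $U$ small enough, $f\Lambda_U\subset\mathcal C$. So $\mathcal S=\Lambda\cap\mathcal C$ is a straight semigroup of exponent $\delta(\Lambda)$.

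Fix $\delta''\in(\delta',\delta(\Lambda))$. For this semigroup, $|E_R|\ge e^{\delta''R}$ for arbitrarily large $R$. By (A.2), $\langle E_R'\rangle$ has the required properties when such an $R$ is large enough. $\square$
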